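\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem*{thm*}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\atom}{\mathrm{atom}}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\E}{\mathbb{E}}
\let\Pr\relax
\DeclareMathOperator{\Pr}{\mathbb{P}}

\begin{document}
\title{Polynomials on the Boolean Cube: Structure and Optimal Anti-Concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How much mass can a polynomial of fixed degree $d$ place on a single value, when its input is uniform in $\{-1,1\}^n$? If it has $\Omega(n^d)$ nonzero coefficients, the answer is known to be of order $n^{-1/2}$. We prove two theorems showing that large atoms occur only for algebraic reasons.

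The first says that every atom has mass at most $n^{-d/2+\eps}$, unless a change of $\eps n^d$ coefficients turns the polynomial into a sum of boundedly many products of polynomials of lower degree. The exponent $d/2$ is optimal.

The second gives the bound $n^{-r/(r+1)+\eps}$, unless the polynomial is close to a sum of fewer than $r$ multiples of linear forms. The case $r=2$ proves a conjecture of Jin, Kwan, Sauermann and Wang on robustly irreducible polynomials, with exponent $2/3$ in every degree.

The proofs use dimension counting, hypercontractivity and polynomial identities for tensors. Along the way we bound the number of zero patterns that many polynomials exhibit on a random subcube.
\end{abstract}

\section{Introduction}

Let $\F$ be $\R$ or $\C$, and let $f$ be a polynomial over $\F$ in $n$ variables, of degree at most $d$. For $x$ uniform in $\{-1,1\}^n$ put
$$
\atom(f)=\max_{z}\Pr[f(x)=z].
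$$
For real $f$, this is the largest jump in the acceptance probability of the polynomial threshold function (PTF) $\sgn(f-t)$ as $t$ varies.

Ben-Eliezer, Lovett and Yadin~\cite{BLY09} bound the power of PTFs by combining anti-concentration with structure. They propose a general plan, in which an arbitrary polynomial is split into a few well distributed pieces. At the scale of the standard deviation such decompositions now exist~\cite{Kan12,DS14}. They reach the cube through the invariance principle, which cannot see events of probability below $n^{-1/2}$. The same value answers the polynomial Littlewood--Offord problem. If $f$ has $\Omega(n^d)$ nonzero coefficients then $\atom(f)=O(n^{-1/2})$~\cite{Gre26}, and multiples of $x_1+\dots+x_n$ show that this is tight. Here we establish the dichotomy between structure and anti-concentration below this barrier.

A form (homogeneous polynomial) of degree $d$ has \emph{strength} at most $r$ if it equals $P_1Q_1+\dots+P_rQ_r$ for forms $P_i,Q_i$ of positive degree. It has \emph{slice rank} at most $r$ if in addition all $P_i$ are linear. Let $f_d$ be the multilinear degree-$d$ part of $f$. We say that $f$ is \emph{$\eps$-far from strength $r$} if $f_d$ differs in more than $\eps n^d$ coefficients from every form over $\F$ of strength at most $r$. Being $\eps$-far from slice rank $r$ is defined in the same way.

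\paragraph{Polynomials of high strength.}
Our first theorem says that a polynomial which cannot be decomposed is as spread out as one can hope.

\begin{thm}\label{thm:strength}
For all $d\ge2$ and $\eps>0$ there are $r$ and $n_0$ with the following property. If $n\ge n_0$ and $f$ is $\eps$-far from strength $r$, then
$$
\atom(f)\le n^{-d/2+\eps}.
$$
\end{thm}

The exponent is optimal. A polynomial with coefficients $\pm1$ is integer valued and has variance $O(n^d)$, so it has an atom of mass $\Omega(n^{-d/2})$. Forms of bounded strength have only $O(n^{d-1})$ parameters. Hence for small $\eps$ almost all polynomials with coefficients $\pm1$ are $\eps$-far from them, by the zero-pattern bound of~\cite{RBG01}. A theorem of this type was proved for $d=2$ by Kwan and Sauermann~\cite{KS20}. We know of none for $d\ge3$.

Summing over atoms gives an estimate for the neighborhood of a threshold.

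\begin{cor}\label{cor:interval}
Let $f$ be as in Theorem~\ref{thm:strength}, with integer coefficients bounded by a constant, and let $\sigma$ be its standard deviation. Then $\Pr[|f(x)-t|\le\delta\sigma]=O(\delta n^{\eps})$ for all $t\in\R$ and all $\delta\ge n^{-d/2}$.
\end{cor}

The estimate used in~\cite{BLY09} is $O(\delta^{1/d})$, plus an error term that is a small power of the largest influence. Corollary~\ref{cor:interval} is linear in $\delta$, down to the spacing of the values of $f$.

\paragraph{Polynomials without linear structure.}
Our second theorem starts from the other end, and asks what is needed to improve on $n^{-1/2}$ at all.

\begin{thm}\label{thm:slice}
Fix $d\ge2$, $r\ge1$ and $\eps>0$. If $n$ is large enough and $f$ is $\eps$-far from slice rank $r-1$, then
$$
\atom(f)\le n^{-r/(r+1)+\eps}.
$$
\end{thm}

Jin, Kwan, Sauermann and Wang~\cite[Conjecture 1.7]{JKSW25} conjectured a power saving over $n^{-1/2}$ for polynomials that cannot be made reducible by changing $o(n^d)$ coefficients. The problem is recorded as open in~\cite{Gre26}. Only $O(n^{d-1})$ monomials lie outside $f_d$, so the case $r=2$ settles it.

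\begin{cor}\label{cor:irreducible}
Fix $d\ge2$ and $\eps>0$, and let $n$ be large. If no change of at most $\eps n^d$ coefficients makes $f$ reducible over $\F$, then $\atom(f)\le n^{-2/3+\eps}$.
\end{cor}

Taking $r$ large gives an inverse theorem for all atoms above $1/n$.

\begin{cor}
Fix $d\ge2$ and $\eps>0$, and let $n$ be large. If $\atom(f)>n^{-1+\eps}$, then $f_d$ differs in at most $\eps n^d$ coefficients from a form of slice rank at most $2/\eps$.
\end{cor}

\subsection{Tools}

\paragraph{Partial assignments and cubes in zero sets.}
Split the variables into $R$ blocks. Two points $x,x'$ span a \emph{cube}, which consists of the $2^R$ points that take each block either from $x$ or from $x'$. For an arbitrary set of density $\alpha$, the Cauchy--Schwarz inequality only guarantees that a random cube lies in the set with probability $\alpha^{2^R}$. For zero sets of polynomials we show that the exponent is linear in $R$.

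\begin{thm}\label{thm:cubes}
Fix $d,R\ge1$ and $0<\gamma<1/2$, and let $n$ be large. Let $Z\subseteq\{-1,1\}^n$ be the zero set of $f$, and suppose that its density is $\alpha\ge n^{-1+2\gamma}$. Take any $R$ blocks that partition the variables and have size at least $n/2R$ each. Let $x$ be uniform, and obtain $x'$ by resampling each coordinate of $x$ independently with probability $\rho=\alpha n^{-\gamma}$. Then the cube spanned by $x$ and $x'$ lies in $Z$ with probability at least $\alpha^{1+R/2}n^{-\gamma R}$.
\end{thm}

The reason is that $\rho^{-1/2}$ polynomials typically cut a random subcube into only a constant number of significant pieces (Lemma~\ref{lem:patterns}). As a result, $Z$ is close to a union of large product sets on most subcubes that it meets. Theorem~\ref{thm:slice} follows, because if $f$ is far from slice rank $r-1$, then almost every direction of a cube in $Z$ must satisfy $r$ independent linear equations.

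Lemma~\ref{lem:patterns} combines the triangular argument of R\'onyai, Babai and Ganapathy~\cite{RBG01} with dimension counting near the middle layer. The latter goes back to Smolensky~\cite{Smo87} and Aspnes et al.~\cite{ABFR94}, and is also central to~\cite{Gre26}. We connect dimensions to subcubes through hypercontractivity.

\paragraph{Decoupling and tensor identities.}
For Theorem~\ref{thm:strength} we first decouple, as in~\cite{CTV06}, using many copies of each block, as in~\cite{KS20}. This yields a large system of multilinear equations. We then replace the random vectors in each of the $d$ slots by very sparse ones, and gain a factor of almost $n^{-1/2}$ per equation and per slot. Comparisons of this kind come from the level-set method of Hal\'asz~\cite{Hal77} and its use in~\cite{KKS95}.

The main work is to show that the equations are robustly independent, except with probability $n^{-A}$ for an arbitrarily large $A$. Here we pass from codimension to rank in the spirit of Schmidt~\cite{Sch85}. We also reconstruct a tensor from an identity satisfied by its subtensors. That idea is from Bik, Draisma and Eggermont~\cite{BDE19} and Draisma and Karam~\cite{DK24}; we need a version that tolerates errors.

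\subsection{Towards the remaining exponents}

Our results fall short of a complete picture in three ways.
\begin{enumerate}
\item \textbf{Irreducible polynomials.} The exponent suggested by the work of Costello~\cite{Cos13} is $1$, and we obtain $2/3$. When $f$ is a function of a few linear forms, the problem becomes one of counting integer points on a hypersurface. Our exponent $r/(r+1)$ corresponds to Andrews' bound~\cite{And63} for strictly convex hypersurfaces in $\R^r$. We expect that further progress needs arithmetic input.
\item \textbf{Intermediate structure.} It is natural to expect the exponent $(j+1)/2$ when $f$ is far from every ideal with boundedly many generators of degree at most $j$. We prove this only for $j=1$ and $j=d-1$.
\item \textbf{Intervals.} Except in Corollary~\ref{cor:interval}, we bound atoms and not intervals. We measure distance by counting coefficients. We obtain no new pseudorandom generator.
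\end{enumerate}

\subsection{Other related work}

Anti-concentration of polynomials on the cube was studied by Costello, Tao and Vu~\cite{CTV06}, and by Razborov and Viola~\cite{RV13} in connection with correlation bounds. Meka, Nguyen and Vu~\cite{MNV16} obtained the exponent $1/2$ from bounds on the average sensitivity of PTFs. The remaining logarithms were removed by an argument of GPT-6 Pro, presented by Grebennikov~\cite{Gre26}. They are also removed by OpenAI's proof of the Gotsman--Linial conjecture~\cite{OAI26}.

Exponents beyond $1/2$ were known for quadratics and for $d$-linear forms~\cite{Cos13,KS20,JKSW25}, and for functions of boundedly many linear forms~\cite{GK25}. Over finite fields, the counterpart of Theorem~\ref{thm:strength} is the theorem that bias implies low rank~\cite{GT09,KL08}.

Section~\ref{sec:prelim} collects notation and quoted results. Section~\ref{sec:partial} proves Theorems~\ref{thm:slice} and~\ref{thm:cubes}, and Section~\ref{sec:strength} proves Theorem~\ref{thm:strength}. Implied constants may depend on all fixed parameters, but never on $n$ or $f$. Logarithms are natural.

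\section{Preliminaries}\label{sec:prelim}

\subsection{The top-degree tensor}

Reducing $f$ modulo $x_i^2=1$ changes neither its values on the cube nor $f_d$, so we assume that $f$ is multilinear. After subtracting a constant we also assume that $\atom(f)=\Pr[f(x)=0]$.

Let $\Phi(i_1,\dots,i_d)=\partial_{i_1}\cdots\partial_{i_d}f$. We regard $\Phi$ also as a symmetric $d$-linear form on $\F^n$. Then $\Phi(x,\dots,x)=d!\,f_d(x)$, and $\Phi(v_1,\dots,v_d)$ is the $d$-th finite difference of $f$ in the directions $v_1,\dots,v_d$. In particular,
\begin{equation}\label{eq:difference}
f\Big(x+\sum_{j\in S}v_j\Big)=0\ \text{ for all }S\subseteq[d]\qquad\Longrightarrow\qquad\Phi(v_1,\dots,v_d)=0.
\end{equation}

\subsection{Random subcubes}

A \emph{$\rho$-random subcube} $\Gamma$ of $\{-1,1\}^N$ leaves each coordinate free with probability $\rho$, independently, and fixes the other coordinates uniformly. We write $\mu_\Gamma(A)=|A\cap\Gamma|/|\Gamma|$. The characters of the cube are $\chi_S(x)=\prod_{i\in S}x_i$.

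Bonami's inequality states that $\|\varphi\|_q^2\le\sum_S(q-1)^{|S|}\hat\varphi(S)^2$ for $q\ge2$ (see~\cite{OD14}). Applying it on each subcube and averaging gives
\begin{equation}\label{eq:bonami}
\E_\Gamma\|\varphi\|_{L^q(\Gamma)}^2\le\sum_S(1+\rho(q-2))^{|S|}\hat\varphi(S)^2\le\sum_Se^{\rho q|S|}\hat\varphi(S)^2.
\end{equation}

\subsection{Anti-concentration of linear forms}

A \emph{$\rho$-sparse sign vector} has independent entries, each equal to $1$ or $-1$ with probability $\rho/2$ and to $0$ otherwise. We allow $\rho=1$. We quote the following theorem. The case of a single point is due to Hal\'asz, and it is the only case used in Section~\ref{sec:partial}.

\begin{thm}[\cite{Hal77,GK25}]\label{thm:halasz}
Suppose that one can form $b$ disjoint bases of $\C^M$ from the vectors $a_1,\dots,a_N\in\C^M$. Let $\mathcal V\subseteq\C^M$ be an algebraic variety of codimension at least $u$ and degree at most $\Delta$. Then for uniform $\xi\in\{-1,1\}^N$,
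$$
\Pr\Big[\sum_i\xi_ia_i\in\mathcal V\Big]=O_{M,\Delta}(b^{-u/2}).
$$
\end{thm}

A family of vectors $a_1,\dots,a_N$ is \emph{$\eta$-robust} in a space $W$ of dimension $w$ if $w$ independent uniform indices give a basis of $W$ with probability at least $\eta$. A list of $r$ linear forms is $\eta$-robust if the columns of its matrix are $\eta$-robust in $\C^r$.

\begin{clm}\label{clm:bases}
Fix $w$ and $\eta$. From an $\eta$-robust family keep each vector independently with probability $\rho$. Except with probability $O(e^{-\Omega(\rho N)})$, the kept vectors contain $\Omega(\rho N)$ disjoint bases of $W$.
\end{clm}

\begin{proof}
With this probability at least $\rho N/2$ vectors are kept. Expose them in random order, $w$ at a time. As long as at most $\eta N/2w$ have been exposed, the next $w$ form a basis with conditional probability at least $\eta/2$. The claim follows from the Chernoff bound.
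\end{proof}

\section{Zero sets under partial assignments}\label{sec:partial}

This section rests on two lemmas. The first bounds the number of zero patterns on a random subcube, where a pattern of density $\mu$ is counted with weight $\mu^\theta$.

\begin{lem}\label{lem:patterns}
Fix $d\ge1$ and $0<\theta<1$. There is a constant $C$ such that the following holds whenever $1/N\le\rho\le1/C$ and $0\le Q\le\rho^{-1/2}$. Let $p_1,\dots,p_Q$ be real polynomials of degree at most $d$ on $\{-1,1\}^N$. For $\sigma\subseteq[Q]$ let $A_\sigma$ be the set of points at which exactly the polynomials indexed by $\sigma$ are nonzero. Let $\Gamma$ be a $\rho$-random subcube.
\begin{enumerate}
\item We have $\E\sum_\sigma\mu_\Gamma(A_\sigma)^\theta\le C$.
\item If $Z$ is the zero set of a real polynomial of degree at most $d$, and $Z$ has density $\alpha$, then $\E\sum_\sigma\mu_\Gamma(A_\sigma\cap Z)^\theta\le C(\sqrt\rho+\alpha)$.
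\end{enumerate}
\end{lem}

The second extracts linear equations from a cube on which $f$ vanishes.

\begin{lem}\label{lem:equations}
Fix $d,r,R,\eps$, and let $f$ be $\eps$-far from slice rank $r-1$. There are a constant $\eta>0$ and a set of $O(n^{r^2d})$ \emph{recipes}. A recipe specifies a set $U\subseteq[R]$ with $|U|\le rd$, and a rule that computes a list $\Lambda$ of $r$ linear forms from vectors $(v_j)_{j\in U}$. If $\Phi$ vanishes on every $d$ of the vectors $v_1,\dots,v_R$, then some recipe yields an $\eta$-robust $\Lambda$ with $\Lambda v_j=0$ for all $j\notin U$.
\end{lem}

We first deduce Theorem~\ref{thm:slice} from Theorem~\ref{thm:cubes} and Lemma~\ref{lem:equations}. The remaining proofs follow in Subsections~\ref{sub:equations}--\ref{sub:patterns}.

\begin{thm*}[Theorem~\ref{thm:slice}, restated]
If $n$ is large and $f$ is $\eps$-far from slice rank $r-1$, then $\atom(f)\le n^{-r/(r+1)+\eps}$.
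\end{thm*}

\begin{proof}
Suppose that $\alpha=\Pr[f=0]$ is larger than this. Set
$$
\gamma=\eps/3,\qquad R=\lceil(2+2r^2d)/\gamma\rceil,\qquad\rho=\alpha n^{-\gamma},\qquad D=\rho n\ge n^\gamma.
$$
Assign each variable to one of $R$ blocks, uniformly and independently. Choose $x,x'$ as in Theorem~\ref{thm:cubes}, and let $v_j$ be the part of $(x'-x)/2$ in block $j$. Let $E$ be the event that $\Phi$ vanishes on every $d$ of $v_1,\dots,v_R$. All blocks have size at least $n/2R$ with probability at least $1/2$. So Theorem~\ref{thm:cubes} and~\eqref{eq:difference} give
$$
\Pr[E]\ge\tfrac12\alpha^{1+R/2}n^{-\gamma R}.
$$

For an upper bound, note that each coordinate independently lies in the support of $v_j$ with probability $\rho/2R$ for each $j$, lies in at most one support, and has a uniform sign. Except with probability $e^{-\Omega(D)}$, the supports cover at most $D=o(n)$ coordinates.

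Fix a recipe and expose $(v_j)_{j\in U}$. This determines $\Lambda$, and we may assume that it is $\eta$-robust. Now expose the other vectors one at a time. As long as at most $D$ coordinates have been used, the unused columns of $\Lambda$ are $\eta/2$-robust. The next vector is a sparse sign vector on these columns, with rate at least $\rho/2R$. By Claim~\ref{clm:bases} and Theorem~\ref{thm:halasz}, it satisfies $\Lambda v_j=0$ with conditional probability $O(D^{-r/2})$. Summing over the recipes of Lemma~\ref{lem:equations},
$$
\Pr[E]=O\big(n^{r^2d}D^{-r(R-rd)/2}\big).
$$

Since $\alpha\ge1/n$ and $D\le n$, the two bounds give $(\alpha D^r)^{R/2}=O(n^{\gamma R+1+2r^2d})$. By the choice of $R$ this is at most $n^{2\gamma R}$. Hence $\alpha D^r\le n^{4\gamma}$, that is, $\alpha^{r+1}\le n^{-r+\gamma(r+4)}$. As $\gamma(r+4)<\eps(r+1)$, this is a contradiction.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:equations}}\label{sub:equations}

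Let $\Lambda=(L_1,\dots,L_\ell)$ be a list of linear forms, possibly empty. For $I\in[n]^{\ell+1}$ let $u_I$ be the vector such that, for every linear form $L$, the value $L(u_I)$ is the minor of $(L,L_1,\dots,L_\ell)$ on the columns $I$. The \emph{defect} of a $k$-linear form $\Psi$ is
$$
\delta_\Lambda(\Psi)=\Pr[\Psi(u_{I_1},\dots,u_{I_k})\ne0],
$$
where $I_1,\dots,I_k$ are independent and uniform. For $k=0$ the defect is $1$ if the scalar $\Psi$ is nonzero, and $0$ otherwise.

\begin{clm}\label{clm:defect}
If $\Lambda$ is $\eta$-robust and $f$ is $\eps$-far from slice rank $\ell$, then $\delta_\Lambda(\Phi)\ge\eps\eta^d$.
\end{clm}

\begin{proof}
Suppose not, and write $I_j=(i_j,I_j')$. With probability at least $\eta^d$, the minors of $\Lambda$ on $I_1',\dots,I_d'$ are all nonzero. So we can fix such $I_1',\dots,I_d'$ for which $\Phi(u_{I_1},\dots,u_{I_d})$ is nonzero for fewer than $\eps n^d$ choices of $(i_1,\dots,i_d)$.

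Let $w_{j,1},\dots,w_{j,\ell}$ be supported on $I_j'$ and dual to $L_1,\dots,L_\ell$. Put $\pi_j(x)=x-\sum_aL_a(x)w_{j,a}$. Then $u_{I_j}$ is a nonzero multiple of $\pi_j(e_{i_j})$. Hence the form $\Phi(\pi_1x,\dots,\pi_dx)$ has fewer than $\eps n^d$ nonzero coefficients. Expanding it shows that it equals $d!\,f_d(x)-\sum_aL_a(x)G_a(x)$ for some forms $G_a$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:equations}]
We add one form at a time, starting from the empty list, which is $1$-robust. Suppose that we have an $\eta$-robust list $\Lambda$ of $\ell<r$ forms that vanishes on $v_j$ for all $j\notin U$.

For $J\subseteq[R]$ with $|J|\le d$, let $\Phi_J$ be the $(d-|J|)$-linear form obtained by substituting $(v_j)_{j\in J}$ into $\Phi$. Put $\eta_i=\eps\eta^d(4R)^{-i}$, and choose a largest $J$ with $\delta_\Lambda(\Phi_J)\ge\eta_{|J|}$. The empty set qualifies by Claim~\ref{clm:defect}. No set of size $d$ qualifies, by hypothesis. So $k=d-|J|\ge1$.

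For random $I_2,\dots,I_k$ consider the linear form
$$
L=\Phi_J(\,\cdot\,,u_{I_2},\dots,u_{I_k}).
$$
With probability at least $\eta_{|J|}/2$ we have $\Pr_I[L(u_I)\ne0]\ge\eta_{|J|}/2$. This says that the list $(L,\Lambda)$ is $\eta_{|J|}/2$-robust. For each $j\notin J$ we have
$$
\Pr[L(v_j)\ne0]=\delta_\Lambda(\Phi_{J\cup\{j\}})<\eta_{|J|}/4R.
$$
So for some $I_2,\dots,I_k$ the new list is robust and vanishes on $v_j$ for all $j\notin U\cup J$.

After $r$ steps we are done. The recipe records the $r$ sets $J$ and the tuples $I$, which contain at most $r^2d$ indices in all.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cubes}}

Put $\theta=\gamma/4$ and $Q=\lfloor\rho^{-1/2}\rfloor$. We apply Lemma~\ref{lem:patterns} to restrictions of the real polynomial $|f|^2$, which has degree at most $2d$. Note that $\sqrt\rho+\alpha\le2\sqrt\alpha$.

Let $\Gamma=\Gamma_1\times\dots\times\Gamma_R$ be a $\rho$-random subcube, written as a product over the blocks. The points $x,x'$ can be generated as independent uniform points of $\Gamma$. For each $j$ choose independent uniform \emph{references} $z^1,\dots,z^Q$ in $\Gamma_{-j}=\prod_{i\ne j}\Gamma_i$. Partition $\Gamma_j$ into \emph{cells}, by putting two points in the same cell if the same references complete them to points of $Z$. The references for block $j$ are independent of $\Gamma_j$, so Lemma~\ref{lem:patterns} applies to these cells.

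Let $x\in\Gamma$ be uniform. Let $y_j$ be uniform in the cell of $x_j$, independently for each $j$. We show that the cube spanned by $x$ and $y$ often lies in $Z$, and then compare $y$ with $x'$.

\paragraph{Few subcubes matter.}
Let $G$ be the event $\mu_\Gamma(Z)\ge\alpha/4$. Then $\Pr[G,\ x\in Z]\ge3\alpha/4$. The second part of Lemma~\ref{lem:patterns}, with $Q=0$, gives
$$
\Pr[G]\le(4/\alpha)^\theta\cdot2C\sqrt\alpha=O(n^\theta\sqrt\alpha).
$$

\paragraph{Cells are large.}
Condition on everything outside block $j$, including $x_{-j}$. The points that complete $x_{-j}$ to a point of $Z$ form a zero set $Z_j$, whose density is $\alpha$ on average. By the second part of Lemma~\ref{lem:patterns}, for any $\kappa>0$,
$$
\Pr[x\in Z,\ \text{the cell of $x_j$ has density below }\kappa]\le\kappa^{1-\theta}\,\E\sum_\sigma\mu_{\Gamma_j}(A_\sigma\cap Z_j)^\theta\le2C\kappa^{1-\theta}\sqrt\alpha.
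$$
Choose $\kappa$ so that the right side equals $\alpha/4R$. Then $\kappa=\Omega(\sqrt\alpha\,n^{-\theta})$.

\paragraph{Cells respect $Z$.}
Given $\Gamma$ and the references, let $H_j$ be the entropy of the cell of $x_j$. Let $S_j$ be the sum of the $\theta$-th powers of the densities of the cells. Shannon entropy is at most R\'enyi entropy of order $\theta$, so
$$
H_j\le\frac{\log S_j}{1-\theta}\le2\Big(\log n+\frac{S_j}{n}\Big).
$$
The first part of Lemma~\ref{lem:patterns} gives $\E S_j\le C$. Therefore $\E[1_GH_j]=O(n^\theta\sqrt\alpha\log n)$.

Now fix $\Gamma$. Regard $x_{-j}$ as one more reference $z^{Q+1}$, and let $b_i=1_Z(x_j,z^i)$. The references are exchangeable, so by the chain rule
$$
H(b_{Q+1}\mid b_1,\dots,b_Q,\ z^1,\dots,z^{Q+1})\le\E[H_j\mid\Gamma]/Q.
$$
Two independent bits of bias $p$ differ with probability $2p(1-p)$, which is at most their entropy. Hence
$$
\Pr[G,\ 1_Z(x_j,x_{-j})\ne1_Z(y_j,x_{-j})]\le\frac{\E[1_GH_j]}{Q}=O(\alpha\, n^{\theta-\gamma/2}\log n)=o(\alpha).
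$$
Given $\Gamma$ and all references, each $y_i$ is uniform in $\Gamma_i$, and the blocks are independent. So the same bound holds for every edge of the cube spanned by $x$ and $y$.

\medskip
Combining the three steps, with probability at least $3\alpha/4-\alpha/4-o(\alpha)\ge\alpha/4$ this cube lies in $Z$ and all $R$ cells have density at least $\kappa$. When the cells are this large, the conditional law of $y$ is at most $\kappa^{-R}$ times the uniform law on $\Gamma$. So the cube spanned by $x$ and $x'$ lies in $Z$ with probability at least $\kappa^R\alpha/4\ge\alpha^{1+R/2}n^{-\gamma R}$. \qed

\subsection{Proof of Lemma~\ref{lem:patterns}}\label{sub:patterns}

Put $a=\sqrt{\rho/\theta}$. We may assume $a\le1/10$, and we have $a^2N\ge1$. Let $k=\lfloor(1/2-a)N\rfloor$. Write $h_A(j)$ for the dimension of the space of real polynomials of degree at most $j$ restricted to $A$. Write $h(j)=\sum_{i\le j}\binom Ni$ for the whole cube, and $h=h(k)$.

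The key step bounds the presence of a set in random subcubes by a dimension.

\begin{clm}\label{clm:rank}
Every $A\subseteq\{-1,1\}^N$ satisfies $h_A(k)\ge\frac h2\,\E\,\mu_\Gamma(A)^\theta$.
\end{clm}

\begin{proof}
Let $s=\E\,\mu_\Gamma(A)^\theta$, and assume $s>0$. Define $\psi(x)=0$ for $x\notin A$, and $\psi(x)=\E[\mu_\Gamma(A)^{\theta-1}\mid x\in\Gamma]$ for $x\in A$. Then $\E\psi=s$.

Put $q=2/\theta$, so that $\rho q=2a^2$. For any function $\varphi$, H\"older's inequality on each subcube, the Cauchy--Schwarz inequality and~\eqref{eq:bonami} give
$$
\E[\psi\varphi]\le\E_\Gamma\big[\mu_\Gamma(A)^{\theta/2}\|\varphi\|_{L^q(\Gamma)}\big]\le\sqrt s\,\Big(\sum_Te^{2a^2|T|}\hat\varphi(T)^2\Big)^{1/2}.
$$
Taking $\hat\varphi(T)=e^{-2a^2|T|}\hat\psi(T)$ yields
\begin{equation}\label{eq:psi}
\sum_Te^{-2a^2|T|}\hat\psi(T)^2\le s.
\end{equation}

Next let $S$ be uniform among the sets of size at most $k$, and let $g=k-|S|$. For $i\le k$ we have $\binom N{i-1}\le e^{-4a}\binom Ni$. Thus $\Pr[g\ge j]\le e^{-4aj}$, and so $\E e^{2ag}\le2$. Fix a set $T$. Given $|S|$, the variable $|S\cap T|$ is hypergeometric with mean at most $(1/2-a)|T|$. Hoeffding's bound on its moment generating function~\cite{Hoe63} gives
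\begin{equation}\label{eq:overlap}
\Pr[|S\triangle T|\le k]\le\E\,e^{2a(g-|T|+2|S\cap T|)}\le2e^{-2a^2|T|}.
\end{equation}

Consider the symmetric matrix $X$ with entries $\E[\psi\chi_S\chi_{S'}]=\hat\psi(S\triangle S')$, for $|S|,|S'|\le k$. Its rank is at most $h_A(k)$, because $\psi$ is supported on $A$. Its trace is $hs$. By~\eqref{eq:overlap} and~\eqref{eq:psi}, $\operatorname{tr}X^2\le2hs$. The inequality $(\operatorname{tr}X)^2\le\operatorname{rank}(X)\operatorname{tr}X^2$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:patterns}]
Let $k'=k+Qd$. We claim that for every set $Z$,
\begin{equation}\label{eq:triangular}
\sum_\sigma h_{A_\sigma\cap Z}(k)\le h_Z(k').
\end{equation}
For each $\sigma$ choose a space $V_\sigma$ of polynomials of degree at most $k$ that has dimension $h_{A_\sigma\cap Z}(k)$ and restricts injectively to $A_\sigma\cap Z$. Let $p_\sigma=\prod_{i\in\sigma}p_i$. Suppose that $\sum_\sigma p_\sigma b_\sigma$ vanishes on $Z$, where $b_\sigma\in V_\sigma$ are not all zero. Take an inclusion-minimal $\sigma$ with $b_\sigma\ne0$. On $A_\sigma$ all other terms vanish and $p_\sigma$ does not. So $b_\sigma$ vanishes on $A_\sigma\cap Z$, a contradiction. This proves~\eqref{eq:triangular}.

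It remains to estimate $h_Z(k')$. Since $1/a\le aN$, we have $\binom N{i+1}\le(1+O(a))\binom Ni$ for all $i\ge k-1/a$. Also $Qd=O(1/a)$. Comparing with the $\lfloor1/a\rfloor$ layers just below $k$, we get $\binom Ni=O(ah)$ for all $i\le k'$. Hence
$$
h(k')=O(h)\qquad\text{and}\qquad h(k')-h(k'-d)=O(ah).
$$
The first part of the lemma now follows from Claim~\ref{clm:rank} and~\eqref{eq:triangular}, with $Z$ the whole cube.

For the second part let $Z=\{p=0\}$. The multiples of $p$ by polynomials of degree at most $k'-d$ vanish on $Z$, and they span a space of dimension $h_{Z^c}(k'-d)$. The matrix with entries $\E[1_{Z^c}\chi_S\chi_{S'}]$, for $|S|,|S'|\le j$, has eigenvalues in $[0,1]$ and trace $(1-\alpha)h(j)$. So $h_{Z^c}(j)\ge(1-\alpha)h(j)$. Therefore
$$
h_Z(k')\le h(k')-(1-\alpha)h(k'-d)=O((a+\alpha)h),
$$
and we conclude as before.
\end{proof}

\section{Anti-concentration for polynomials of high strength}\label{sec:strength}

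A tensor of order $k$ is a function on a product $B_1\times\dots\times B_k$ of finite sets, which we call its slots. It has \emph{partition rank} at most $r$ if it is a sum of $r$ terms, each the product of a function of some slots and a function of the other slots, with both sets of slots nonempty. For $k=1$ this means that the tensor is zero. Ranks are taken over $\C$ unless stated otherwise. An \emph{$m$-sample} is the $m\times\dots\times m$ tensor obtained by drawing $m$ indices from each slot, independently and uniformly.

A \emph{stack} is a list of tensors of the same shape. Its \emph{rank} is the least partition rank of a nontrivial linear combination of them. A stack is \emph{$(m,r,\eta)$-rich} if its $m$-sample has rank more than $r$ with probability at least $\eta$; here the same indices are used for all its tensors. Contracting the last slot of a stack of $M$ tensors of order $k$ with each of $s$ vectors gives a stack of $Ms$ tensors of order $k-1$.

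We need three lemmas. The first says that high strength is visible in small samples.

\begin{lem}\label{lem:rich}
For all $d\ge2$ and $r$ there are $m$ and $r^*$ with the following property. For every $\eps>0$ there is $\eta>0$ such that if $f$ is $\eps$-far from strength $r^*$, then $\Phi$ is $(m,r,\eta)$-rich.
\end{lem}

The second says that richness survives random contractions. It is essential that $r$ does not depend on $m$.

\begin{lem}\label{lem:contract}
For all $k\ge2$ and all $M,s,u,r'$ there is $r$ such that the following holds for all fixed $m$ and $\eta$. Take an $(m,r,\eta)$-rich stack of $M$ tensors of order $k$, whose last slot has size $N$. Contract it with $s$ independent vectors, each the sum of a fixed vector and a $\rho$-sparse sign vector. Then the result is $(m,r',\eta/4)$-rich, except with probability $O((\rho N)^{-u/2})$.
\end{lem}

The third compares a dense random sum with a sparse one.

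\begin{lem}\label{lem:sparse}
Suppose that $a_1,\dots,a_N\in\C^M$ contain $b$ disjoint bases. Let $8/b<\rho\le1/4$ and $1\le\tau\le1/\rho$. Let $\xi\in\{-1,1\}^N$ be uniform, and let $w$ be a $\rho$-sparse sign vector. Then
$$
\max_z\Pr\Big[\sum_i\xi_ia_i=z\Big]\le O_M\big((\rho\tau)^{M/2}\big)\Pr\Big[\sum_iw_ia_i=0\Big]+e^{-\tau}.
$$
\end{lem}

\begin{thm*}[Theorem~\ref{thm:strength}, restated]
If $r$ is large in terms of $d$ and $\eps$, $n$ is large, and $f$ is $\eps$-far from strength $r$, then $\atom(f)\le n^{-d/2+\eps}$.
\end{thm*}

\begin{proof}
Choose $0<\gamma<1$ and an integer $s$ such that
\begin{equation}\label{eq:choice}
(1-\gamma)\Big(\frac s{s+1}\Big)^d\cdot\frac d2>\frac d2-\eps.
\end{equation}
Put $\rho=n^{\gamma-1}$ and $u=\lceil2ds^d/\gamma\rceil$. Let $r_1=0$. For $k=2,\dots,d$ let $r_k$ be given by Lemma~\ref{lem:contract} with $M=s^{d-k}$ and $r'=r_{k-1}$. Lemma~\ref{lem:rich}, applied to $r_d$, supplies $m$, $\eta$ and the strength $r$ required in the theorem. Thus $\Phi$ is $(m,r_d,\eta)$-rich.

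Partition the variables at random into blocks $B_1,\dots,B_d$ of nearly equal sizes. On average, an $m$-sample of $\Phi$ restricted to $B_1\times\dots\times B_d$ is within $o(1)$ in total variation of an $m$-sample of $\Phi$. So we can fix a partition for which the restricted tensor is $(m,r_d,\eta/2)$-rich.

For each $j$ draw independent uniform points $y_j^0,\dots,y_j^s\in\{-1,1\}^{B_j}$, and independent $\rho$-sparse sign vectors $w_j^1,\dots,w_j^s$ on $B_j$. For $0\le t\le d$ let $p_t$ be the probability that
$$
\Phi(v_1^{a_1},\dots,v_d^{a_d})=0\qquad\text{for all }(a_1,\dots,a_d)\in[s]^d,
$$
where $v_j^a=w_j^a$ for $j\le t$, and $v_j^a=y_j^a-y_j^0$ for $j>t$.

Let $\alpha=\Pr[f=0]$. By Jensen's inequality, applied in one block at a time, $f$ vanishes at all $(s+1)^d$ points $(y_1^{a_1},\dots,y_d^{a_d})$ with probability at least $\alpha^{(s+1)^d}$. By~\eqref{eq:difference},
$$
p_0\ge\alpha^{(s+1)^d}.
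$$

We now compare $p_{t-1}$ with $p_t$. Condition on $y_1^0,\dots,y_d^0$, and contract every slot $j\ne t$ with its $s$ vectors. This gives a list $\Lambda$ of $s^{d-1}$ linear forms on $B_t$, with the same distribution in both experiments. Apply Lemma~\ref{lem:contract} $d-1$ times. Except with probability $O(n^{-ds^d})$, the stack $\Lambda$ is $(m,0,\Omega(1))$-rich.

In that case $m$ random columns of $\Lambda$ have full row rank with probability $\Omega(1)$, so $\Lambda$ is $\Omega(1)$-robust. By Claim~\ref{clm:bases} its columns contain $\Omega(n)$ disjoint bases. The event defining $p_{t-1}$ is that $\Lambda y_t^a=\Lambda y_t^0$ for all $a\in[s]$. The event defining $p_t$ is that $\Lambda w_t^a=0$ for all $a\in[s]$. Apply Lemma~\ref{lem:sparse} with $\tau=\log^2n$ to each of the $s$ independent vectors, and average over $\Lambda$. We get
$$
p_{t-1}\le O\big((\rho\log^2n)^{s^d/2}\big)\,p_t+O(n^{-ds^d}).
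$$
Since $p_d\le1$, it follows that $\alpha^{(s+1)^d}=O\big((\rho\log^2n)^{ds^d/2}\big)$. By~\eqref{eq:choice}, $\alpha\le n^{-d/2+\eps}$ for large $n$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:rich}}

Consider polynomials in the entries of an $m\times\dots\times m$ tensor of order $k$. Call such a polynomial \emph{balanced}, of size $m$, if each of its monomials is a product of $m$ entries that together use every index of every slot exactly once. There are $(m!)^{k-1}$ such monomials.

\begin{clm}\label{clm:identity}
The following statements hold.
\begin{enumerate}
\item For all $k$ and $r$ there is a nonzero balanced polynomial, with integer coefficients, that vanishes on all tensors of partition rank at most $r$.
\item Let $P$ be a nonzero balanced polynomial of size $m$ with integer coefficients. For every $\eps>0$ there is $\eta>0$ with the following property. If $P$ is nonzero on the $m$-sample of a tensor $T$ over $\F$ with probability less than $\eta$, then outside an $\eps$ fraction of its entries $T$ agrees with a tensor of partition rank at most $(m!)^{k-1}$ over $\F$. In particular, if $P$ vanishes on all samples, then $T$ itself has partition rank at most $(m!)^{k-1}$.
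\item Let $k\ge2$. If every contraction of the last slot of $T$ with a vector has partition rank at most $r$, then the partition rank of $T$ is bounded in terms of $k$ and $r$.
\end{enumerate}
\end{clm}

\begin{proof}
(1) For $k=1$ take a single entry. For $k\ge2$, write a general tensor of partition rank at most $r$ as a sum of $q\le2^kr$ products whose factors have indeterminate entries. Substitute this into a balanced monomial and expand. A resulting monomial is determined by two pieces of data. The first is which product each index belongs to, with at most $q^{km}$ choices. The second is how the indices are grouped into entries of the factors. Every product has two factors, so there are at most $(m!)^{k-2}$ groupings. Once $m!>q^{km}$, the $(m!)^{k-1}$ balanced monomials become linearly dependent over $\mathbb Q$ after the substitution.

(2) We use induction on $m$. After permuting the indices in each slot, we may assume that the entry $T_{m,\dots,m}$ occurs in $P$. Write $P=T_{m,\dots,m}P_1+P_2$. Here $P_1$ is nonzero and balanced of size $m-1$, and in each monomial of $P_2$ the last indices of the $k$ slots are spread over at least two entries. If $m=1$, then $P_1$ is a constant, $P_2=0$, and we take $\eta=\eps$.

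For $m>1$ let $\eta_1$ be the constant given by induction for $P_1$, and take $\eta=\eps\eta_1$. If $P_1$ is nonzero with probability less than $\eta_1$, we are done by induction. Otherwise we can fix the first $m-1$ indices in each slot so that $P_1\ne0$, and so that $P=0$ for all but an $\eps$ fraction of the choices $(i_1,\dots,i_k)$ of last indices. For these choices $T(i_1,\dots,i_k)=-P_2/P_1$. Each monomial of $P_2$, as a function of $(i_1,\dots,i_k)$, has partition rank at most $1$. This proves the first statement. The second follows by taking $\eps$ smaller than the weight of one entry.

(3) Take $P$ from (1) for order $k-1$, of size $m$. Given an $m$-sample of $T$, let $T_1,\dots,T_m$ be its slices in the last slot. Then $P(t_1T_1+\dots+t_mT_m)$ vanishes identically in $t$. Its coefficient of $t_1\cdots t_m$ is a nonzero balanced polynomial of order $k$ in the entries of the sample. Now apply (2).
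\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rich}]
Take $P$ from Claim~\ref{clm:identity}(1) for order $d$ and rank $r$. Let $m$ be its size, put $r^*=(m!)^{d-1}$, and take $\eta$ from Claim~\ref{clm:identity}(2). If $\Phi$ is not $(m,r,\eta)$-rich, then $P$ is nonzero on a sample with probability less than $\eta$. So $\Phi$ agrees, outside $\eps n^d$ entries, with a tensor $T$ of partition rank at most $r^*$ over $\F$. The form $T(x,\dots,x)/d!$ has strength at most $r^*$, and it differs from $f_d$ in at most $\eps n^d$ coefficients.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:contract}}

Let $\mathcal S$ be the vector space of stacks of $M$ tensors of order $k-1$ and shape $m\times\dots\times m$. For a subspace $W\subseteq\mathcal S$, define its \emph{rank} to be the rank of the order-$k$ stack whose slices in the last slot are a basis of $W$. Any stack whose slices lie in $W$ has rank at most that of $W$.

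Take $P$ from Claim~\ref{clm:identity}(1) for order $k-1$ and rank $r'$. Let $\mathcal K$ be the variety of $m\times\dots\times m$ tensors on all of whose samples $P$ vanishes. It contains every tensor of partition rank at most $r'$. By Claim~\ref{clm:identity}(2), its members have partition rank at most some $r''$ that does not depend on $m$.

Regard an element of $\mathcal S^s$ as a stack of $Ms$ tensors. Let $\mathcal V\subseteq\mathcal S^s$ consist of the stacks that have a nontrivial linear combination in $\mathcal K$. It is a variety, being the projection of a closed set along the projective space of coefficient vectors. It contains every stack of rank at most $r'$.

\begin{clm}\label{clm:codim}
There is $r$, depending only on $k,M,s,u,r'$, with the following property. If $W\subseteq\mathcal S$ has rank more than $r$, and $\mathcal A$ is a translate of $W^s$, then $\mathcal V\cap\mathcal A$ has codimension at least $u$ in $\mathcal A$.
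\end{clm}

\begin{proof}
Suppose that the codimension is smaller, and put $u'=u+Ms$. The space of coefficient vectors has dimension less than $Ms$. So for some nonzero $(c_1,\dots,c_s)\in(\C^M)^s$, the set of $(X^1,\dots,X^s)\in\mathcal A$ with $\sum_ac_a\cdot X^a\in\mathcal K$ is nonempty and has codimension at most $u'$. Say $c_1\ne0$. We can fix $X^2,\dots,X^s$ so that the admissible $X^1$ still have codimension at most $u'$. Take an irreducible component of largest dimension, and translate it by one of its points. This gives an irreducible variety $Y\subseteq W$ of codimension at most $u'$, on which $c_1\cdot X$ has partition rank at most $2r''$.

Let $Y_j$ be the set of sums of $j$ scalar multiples of points of $Y$. These sets are constructible, and their closures are irreducible and increasing. The dimension increases strictly until the closure is stable under addition. So for some $j\le u'+1$ the closure of $Y_j$ is a linear subspace $W'\subseteq W$, of codimension at most $u'$. Since $Y_j$ contains a dense open subset of $W'$, we have $Y_j+Y_j=W'$.

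Thus $c_1\cdot X$ has partition rank at most $4(u'+1)r''$ for all $X\in W'$. By Claim~\ref{clm:identity}(3), the order-$k$ tensor with slices $c_1\cdot X$, for $X$ in a basis of $W'$, has bounded partition rank. Extending to a basis of $W$ adds at most $u'$ slices, each of which raises the partition rank by at most $1$. So the rank of $W$ is bounded in terms of $k,M,s,u,r'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:contract}]
Take $r$ from Claim~\ref{clm:codim}. A \emph{position} is a choice of $m$ indices in each of the first $k-1$ slots. At a given position, every index $i$ of the last slot determines a slice $a_i\in\mathcal S$. Call the position \emph{good} if $m$ random slices form a stack of rank more than $r$ with probability at least $\eta/2$. At least an $\eta/2$ fraction of the positions are good.

Fix a good position, and put $\delta_w=2^{-w}\eta/4m$. Choose a subspace $W\subseteq\mathcal S$ of least dimension $w$ such that at most a $\delta_w$ fraction of the $a_i$ lie outside $W$. The whole space qualifies, so $W$ exists. By minimality, for every proper subspace $W'\subset W$, at least a $\delta_w$ fraction of the $a_i$ lie in $W\setminus W'$. Hence the $a_i$ are $\delta_w^w$-robust in $W$. Moreover, $m$ random slices all lie in $W$ with probability at least $1-\eta/4$. So some stack of rank more than $r$ has all its slices in $W$, and $W$ has rank more than $r$.

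The sample of the contracted stack at this position is
$$
X=\Big(\sum_iv_i^1a_i,\ \dots,\ \sum_iv_i^sa_i\Big)\in\mathcal S^s,
$$
where $v^1,\dots,v^s$ are the contracting vectors. Condition on the supports of the sparse sign vectors, and on their signs at the indices with $a_i\notin W$. Then $X$ is a fixed point plus a random signed sum of vectors of $W^s$. By Claim~\ref{clm:bases}, these vectors contain $\Omega(\rho N)$ disjoint bases of $W^s$, except with probability $O(e^{-\Omega(\rho N)})$.

By B\'ezout's theorem, the intersection of $\mathcal V$ with an affine subspace has bounded degree. Claim~\ref{clm:codim} and Theorem~\ref{thm:halasz} now show that $X$ has rank at most $r'$ with probability $O((\rho N)^{-u/2})$.

If the contracted stack is not $(m,r',\eta/4)$-rich, then this event occurs for at least half of the good positions. Markov's inequality completes the proof.
\end{proof}

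\subsection{Proof of Lemma~\ref{lem:sparse}}

The group generated by the $a_i$ is free abelian of finite rank. Let $\theta$ be a uniform homomorphism from it to $\R/\mathbb Z$. These homomorphisms form a torus, whose Haar measure we denote by $\nu$. Let $\|\cdot\|$ be the distance to the nearest integer, and put
$$
g(\theta)=\sum_i\|\theta(a_i)\|^2,\qquad S_t=\{\theta:g(\theta)\le t\}.
$$
Writing each $\xi_i$ in terms of a uniform bit in $\{0,1\}$, Fourier inversion gives
$$
\max_z\Pr\Big[\sum_i\xi_ia_i=z\Big]\le\E\prod_i|\cos\pi\theta(a_i)|\le\E\,e^{-g(\theta)}\le\nu(S_\tau)+e^{-\tau}.
$$
Since $\rho\le1/4$, it also gives
$$
\Pr\Big[\sum_iw_ia_i=0\Big]=\E\prod_i\big(1-\rho+\rho\cos2\pi\theta(a_i)\big)\ge\E\,e^{-4\pi^2\rho g(\theta)}\ge e^{-4\pi^2}\nu(S_{1/\rho}).
$$
Let $\lambda=\lfloor(\rho\tau)^{-1/2}\rfloor\ge1$. It suffices to prove that $\nu(S_{1/\rho})\ge\lambda^M\nu(S_\tau)/2$.

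For each $\theta\in S_\tau$, at least half of the $b$ disjoint bases contribute at most $2\tau/b$ to $g(\theta)$. So there is one basis for which the set $A$ of $\theta\in S_\tau$ with this property has measure at least $\nu(S_\tau)/2$. Evaluation on this basis is a surjective homomorphism $\phi$ onto $(\R/\mathbb Z)^M$. It maps $A$ into the ball of radius $\sqrt{2\tau/b}$ around the origin, and this radius is less than $1/(2\lambda)$ because $\rho b>8$.

The function $\sqrt g$ satisfies the triangle inequality, so the $\lambda$-fold sumset of $A$ lies in $S_{1/\rho}$. The fiber of this sumset over $\lambda y$ contains a translate of the fiber of $A$ over $y$. On the ball, the map $y\mapsto\lambda y$ is injective and multiplies volume by $\lambda^M$. Integrating over the fibers of $\phi$ gives $\nu(S_{1/\rho})\ge\lambda^M\nu(A)$, as required. \qed

\end{document}
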